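\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\SO}{{\rm SO}}
\newcommand{\SU}{{\rm SU}}
\newcommand{\PU}{{\rm PU}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\W}{\mathcal{W}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}{Definition}
\newtheorem{question}{Question}

\newcommand{\Pf}{{\em Proof}. }
\newcommand{\EPf}{\hfill$\Box$\vspace{.4cm}}
\numberwithin{equation}{section}

\title{Geometrically infinite deformations of real hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that discrete and faithful representations of lattices of $\SO(n,1)$ into $\SO(n+1,1)$ and $\SU(n,1)$ can be geometrically infinite, for every $n\geqslant 3$. Every cocompact arithmetic lattice of simplest type, and every Bianchi group, has a finite-index subgroup with uncountably many discrete, faithful, type-preserving and geometrically infinite bending deformations into each of these two groups. For $n\geqslant 4$ we also obtain discrete and faithful representations of closed hyperbolic $n$-manifold groups with infinitely many cusps. Both results follow from an extension theorem: any finitely generated free discrete subgroup of the target group whose domain of discontinuity has an invariant component is contained, up to conjugacy, in a discrete and faithful bending deformation of such a lattice.
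\end{abstract}

\section{Introduction}

Let $\Gamma$ be a lattice in $H=\SO^0(n,1)$, and let $G$ be one of the two rank-one groups $\SO^0(n+1,1)$ and $\SU(n,1)$ lying immediately above $H$. Three questions arise about the discrete and faithful representations of $\Gamma$ into $G$:
\begin{itemize}
\item[(1)] Are there any, apart from the conjugates of the inclusion?
\item[(2)] Are they all geometrically finite?
\item[(3)] If not, how complicated can they be?
\end{itemize}

For $n=2$ and $G=\SO^0(3,1)$ the answers are classical. Quasi-Fuchsian representations are abundant, and Bers \cite{Be} and Greenberg \cite{Gr} discovered that some of their limits are discrete, faithful and geometrically infinite. These \emph{degenerate} groups became a central object in the theory of Kleinian groups.

For $n\geqslant 3$ the work we know of addresses the first question. The main source of examples is \emph{bending} along totally geodesic hypersurfaces, in the form given by Johnson--Millson \cite{JM}. If $\Gamma$ is cocompact then small deformations are convex-cocompact, hence discrete and faithful \cite{Gui}. If $\Gamma$ has cusps then one must control the cusp groups; see Bowditch \cite{Bo2} and Guilloux--Weisman \cite{GW}. Ballas--Paupert--Will \cite{BPW} construct deformations of the figure-eight knot group, the Bianchi groups and arithmetic lattices in all dimensions. They single out the \emph{strongly parabolic-preserving} representations, for which cusp groups remain parabolic and discrete, and ask whether these are discrete and faithful near the inclusion. Far from the inclusion, Apanasov--Tetenov \cite{AT} produced representations whose limit set is a wild sphere, but these are still geometrically finite.

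This paper is about the second and third questions. There are reasons to expect geometric finiteness when $n\geqslant 3$. Degenerate ends of 3-manifolds are built from laminations and mapping classes, whereas a closed hyperbolic $n$-manifold group has no cyclic splitting and a finite outer automorphism group. Geometrically infinite groups do exist in higher dimensions \cite{KP,K1,BM} (see the surveys \cite{K2,K3}), and rigid hyperbolic groups can be distorted in other hyperbolic groups \cite{IK}. However, we know of no earlier geometrically infinite discrete and faithful representation of a lattice of $\SO(n,1)$, $n\geqslant 3$, into either group $G$. We show that they exist in every dimension.

From now on we replace $\SU(n,1)$ by $\PU(n,1)$. This loses nothing, since bending deformations lift to $\SU(n,1)$.

\begin{dfn}
A lattice $\Gamma_0<\SO^0(n,1)$ is \emph{admissible} if it is arithmetic of simplest type and some hyperplane of ${\rm H}^n_\R$ has cocompact stabilizer in $\Gamma_0$.
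\end{dfn}

Cocompact arithmetic lattices of simplest type are admissible, and they exist in all dimensions. The Bianchi groups and the figure-eight knot group are also admissible (see Chapter 9 of \cite{MR}). Below, a \emph{bending deformation} is always taken along a closed, embedded, totally geodesic hypersurface, with one angle for each component.

\begin{thm}\label{degenerate}
Let $n\geqslant 3$, let $G=\SO^0(n+1,1)$ or $\PU(n,1)$, and let $\Gamma_0<\SO^0(n,1)$ be an admissible lattice. Then some torsion-free finite-index subgroup $\Gamma<\Gamma_0$ has uncountably many pairwise non-conjugate bending deformations $\rho:\Gamma\to G$ which are discrete, faithful, type-preserving and geometrically infinite.

Each of them is a limit of non-faithful bending deformations. If $\Gamma_0$ is cocompact, each of them is also a limit of convex-cocompact bending deformations.
\end{thm}

Here \emph{type-preserving} means that parabolics go to parabolics and loxodromics to loxodromics. In particular $\rho(\Gamma)$ is purely loxodromic when $\Gamma$ is cocompact.

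Sullivan's theorem that a finitely generated Kleinian group has finitely many cusps fails in higher dimensions, by an example of M.~Kapovich \cite{K1}. We show that it fails even for the fundamental groups of closed hyperbolic manifolds.

\begin{thm}\label{cusps}
Let $n\geqslant 4$, let $G=\SO^0(n+1,1)$ or $\PU(n,1)$, and let $\Gamma_0<\SO^0(n,1)$ be a cocompact admissible lattice. Then some finite-index subgroup of $\Gamma_0$ has a discrete and faithful bending deformation into $G$ whose image has infinitely many conjugacy classes of maximal parabolic subgroups.
\end{thm}

Both statements come from our main result, which is an answer to question (3). It says that, after passing to finite covers, these rigid lattices reproduce the behavior of free Kleinian groups.

\begin{thm}\label{main}
Let $n\geqslant 3$, let $G=\SO^0(n+1,1)$ or $\PU(n,1)$, and let $\Gamma_0<\SO^0(n,1)$ be an admissible lattice. Let $F$ be a non-trivial finitely generated free group and $\sigma:F\to G$ a discrete and faithful representation. Assume that $\sigma(F)$ preserves a non-empty connected open subset $\Omega$ of its domain of discontinuity.

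Then there exist a torsion-free finite-index subgroup $\Gamma<\Gamma_0$, an embedding of $F$ in $\Gamma$ as a malnormal convex-cocompact subgroup, and a bending deformation $\rho:\Gamma\to G$ such that:
\begin{enumerate}
\item[(a)] $\rho$ is discrete and faithful, and $\rho|_F$ is conjugate to $\sigma$.
\item[(b)] On each cusp group $\rho$ is conjugate to the inclusion. If $\gamma\in\Gamma$ is loxodromic and not conjugate into $F$, then $\rho(\gamma)$ is loxodromic.
\item[(c)] If $\sigma(F)$ is geometrically infinite then so is $\rho(\Gamma)$. If $\Gamma$ is cocompact and $\sigma$ is convex-cocompact then so is $\rho$.
\end{enumerate}
\end{thm}

{\bf Remarks:}
\begin{itemize}
\item The hypothesis on $\Omega$ holds for \emph{every} discrete free subgroup of $\SO^0(n,1)<G$.
\item Bending along closed hypersurfaces is always strongly parabolic-preserving. So Theorem~\ref{degenerate} shows that, away from the inclusion, this condition does not make discrete and faithful representations stable, even type-preserving ones. This does not bear on the local question asked in \cite{BPW}.
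\item Scaling the angles joins $\rho$ to the inclusion, but we do not prove that any such path can be chosen to consist of discrete and faithful representations (see Question~\ref{path}). We also do not treat non-cocompact lattices without closed totally geodesic hypersurfaces.
\end{itemize}

The proof of Theorem~\ref{main} has three steps. In Section~\ref{necklaces} we thread a necklace of mutually tangent copies of $\partial{\rm H}^n_\R$ through $\Omega/\sigma(F)$. In Section~\ref{opening} we open each tangency into a fold of angle close to $\pi$. Mixing allows us to do this so that the unfolded necklace is a Schottky subgroup of the given lattice $\Gamma_0$, while the folded holonomy stays exactly equal to $\sigma$. In the rest of Section~\ref{bending} we extend the folds to a suitable finite cover and prove discreteness. Section~\ref{examples} contains the applications.

Several ingredients have a history. Chains of round spheres were used to build representations by Gromov--Lawson--Thurston \cite{GLT}, Kuiper \cite{Ku} and Apanasov--Tetenov \cite{AT}. The use of mixing follows Eskin--McMullen \cite{EM}. The cover is built by combining a ping-pong argument in the style of Gitik \cite{Gi} and Baker--Cooper \cite{BC} with the separability theorem of Bergeron--Haglund--Wise \cite{BHW}.

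\section{Background on real and complex hyperbolic space}\label{background}

{\bf The two models:} Let $Y={\rm H}^n_\R$ be the hyperbolic space of $(\R^{n,1},\la\cdot,\cdot\ra)$ and let $S=\partial Y$. In the \emph{real case}, $G=\SO^0(n+1,1)$ acts on $\R^{n,1}\oplus\R e$, with $e$ a unit vector, and $X={\rm H}^{n+1}_\R$. In the \emph{complex case}, $G=\PU(n,1)$ and $X={\rm H}^n_\C$, with curvature in $[-4,-1]$.

In both cases $Y$ is totally geodesic in $X$. Its stabilizer in $G$ is identified with ${\rm Isom}(Y)=H\sqcup H^-$, where $H^-$ is the set of orientation-reversing isometries. In the real case the elements of $H^-$ exchange the two balls bounded by $S$ in $\partial X$. We identify $S$ with the set of future null vectors whose time coordinate is 1.

\medskip

{\bf Rotations and their limits:} For $\nu\in\R^{n,1}$ define $E_\nu$ in the Lie algebra $\mathfrak g$ of $G$ by
\[
E_\nu v=\la v,\nu\ra e-\la v,e\ra\nu\quad\mbox{(real case)},\qquad
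E_\nu v=i\la v,\nu\ra\nu\quad\mbox{(complex case)}.
\]
For $h\in{\rm Isom}(Y)$ we have $\Ad(h)E_\nu=\pm E_{h\nu}$. The sign is $+$ if $h\in H$, and always in the complex case.

If $\nu$ is a unit spacelike vector, $\exp(\theta E_\nu)$ is the \emph{rotation of angle $\theta$} about the hyperplane $W=\nu^\perp$ of $Y$. It fixes $W$ pointwise, and turns tangent vectors at points of $W$ by at most $|\theta|$. It commutes with the elements of $H$ that preserve each side of $W$. The rotation of angle $\pi$ is the reflection $r_\nu\in H^-$.

If $\xi\in S$, then $\exp(tE_\xi)$ is unipotent. In coordinates where $\xi=\infty$, it is a translation perpendicular to $S$ in the real case and a vertical Heisenberg translation in the complex case. Direct computation gives
\begin{equation}\label{meet}
\exp(\theta E_\nu)S\cap S=\partial W\quad(\theta\notin\pi\Z),\qquad
\exp(tE_\xi)S\cap S=\{\xi\}\quad(t\neq0).
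\end{equation}
The elements $E_\xi$, $\xi\in S$, span a complement $\mathfrak v$ to the Lie algebra of $H$, and $\mathfrak v+[\mathfrak v,\mathfrak v]=\mathfrak g$.

A \emph{sphere} will mean a translate $gS$ with $g\in G$. The spheres $gS$ and $g\exp(tE_\xi)S$, $t\neq0$, are called \emph{tangent}. This relation is symmetric, and in the real case it is ordinary tangency.

\medskip

{\bf Coarse geometry:} We use two standard facts about hyperbolic spaces (see \cite{GH}). Both hold with a universal constant $c_0>0$.
\begin{itemize}
\item[(G1)] Let $\pi_W$ be the orthogonal projection to a hyperplane $W\subset Y$. If $d(\pi_Wy,\pi_Wy')\geqslant c_0$, then $[y,y']$ passes within $c_0$ of both $\pi_Wy$ and $\pi_Wy'$.
\item[(G2)] Let $p_0,\dots,p_N\in X$ and $d_j=d(p_{j-1},p_j)$. If $d(p_{j-1},p_{j+1})\geqslant d_j+d_{j+1}-\kappa$ and $d_j\geqslant2(\kappa+c_0)$ for all $j$, then $d(p_0,p_N)\geqslant\frac12\sum_j d_j$.
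\end{itemize}
Geometric finiteness is meant in the sense of \cite{Bo1}. By Hruska \cite{Hr}, a finitely generated undistorted subgroup of a geometrically finite group is geometrically finite.

\medskip

{\bf Admissible lattices:} We replace $\Gamma_0$ by a torsion-free subgroup of finite index. A hyperplane is \emph{cocompact} if its stabilizer in $\Gamma_0$ acts cocompactly on it. We need three properties of $\Gamma_0$.
\begin{itemize}
\item[(A1)] Cocompact hyperplanes are dense among all hyperplanes. This holds because the commensurator of $\Gamma_0$ is dense in $H$.
\item[(A2)] Let $(a_s)$ be a one-parameter group of transvections, and let $U,V\subset H$ be non-empty open sets. Then $\Gamma_0\cap Ua_sV\neq\emptyset$ for all large $s$. This follows from mixing on $\Gamma_0\backslash H$ \cite{Mo}.
\item[(A3)] Every convex-cocompact subgroup of $\Gamma_0$ is an intersection of finite-index subgroups \cite{BHW}.
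\end{itemize}

\section{Necklaces in the domain of discontinuity}\label{necklaces}

Fix $\sigma$ and $\Omega$ as in Theorem~\ref{main}, and a basis $w_1,\dots,w_p$ of $F$. Through $\sigma$, the group $F$ acts freely and properly on $X\cup\Omega$. We conjugate $\sigma$ and $\Omega$ by elements of $G$ whenever convenient.

\subsection{Links and necklaces}

Consider a word
\begin{equation}\label{word}
\exp(t_1E_{\xi_1})h_1\cdots\exp(t_mE_{\xi_m})h_m,\qquad \xi_j\in S,\ t_j\in\R,\ h_j\in H^-.
\end{equation}
We call it \emph{flexible} if its value, as a function of $(t_1,\dots,t_m)$, is a submersion to $G$ at the given point. A word containing a flexible subword is flexible.

\begin{lem}\label{flex}
Let $m=2\dim G$ and fix $h_1,\dots,h_m$. Then (\ref{word}) is flexible for an open dense set of parameters $(\xi_j,t_j)_j\in(S\times\R)^m$.
\end{lem}

\Pf By analyticity it suffices to find one flexible word. Let $g_j$ be the product of the first $j$ factors $\exp(tE_\xi)h$. Flexibility means that the vectors $\Ad(g_{j-1})E_{\xi_j}$ span $\mathfrak g$.

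Let $\mathfrak w$ be the span of the first $j$ vectors, and suppose that no choice of the next two factors enlarges it. Then $\Ad(g_j)^{-1}\mathfrak w$ contains $\mathfrak v$ and $\Ad(\exp tE_\xi)\mathfrak v$ for all $\xi$ and $t$. It therefore contains $\mathfrak v+[\mathfrak v,\mathfrak v]=\mathfrak g$. So we can increase the dimension every two steps until it reaches $\dim G$. \EPf

A \emph{link} is an element $\exp(tE_\xi)h$ with $\xi\in S$, $t\neq0$ and $h\in H^-$. Suppose that each generator is written as a product of links:
\begin{equation}\label{factor}
\sigma(w_i)=u_{i,1}\cdots u_{i,k_i}.
\end{equation}
Let $T$ be the Cayley tree of $F$, with each edge from $w$ to $ww_i$ subdivided into $k_i$ edges. To the $j$-th vertex $v$ along this segment we attach
\[
g_v=\sigma(w)u_{i,1}\cdots u_{i,j},\qquad A_v=g_vS.
\]
Then $A_{wv}=\sigma(w)A_v$, and adjacent vertices carry tangent spheres.

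\begin{dfn}
The factorizations (\ref{factor}) form a \emph{necklace} for $\sigma$ if:
\begin{itemize}
\item[(N1)] every $A_v$ is contained in $\Omega$;
\item[(N2)] $A_v\cap A_{v'}=\emptyset$ whenever $v,v'$ are distinct and not adjacent;
\item[(N3)] each of the $p$ words is flexible.
\end{itemize}
\end{dfn}

Since the action on $\Omega$ is proper, (N1) and (N2) persist when the spheres are moved slightly and equivariantly.

\begin{prop}\label{exists}
Some conjugate of $\sigma$ has a necklace.
\end{prop}

\subsection{Necklaces in real hyperbolic space}

\Pf (of Proposition~\ref{exists}, real case) Choose a small closed round ball $B\subset\Omega$ whose translates are pairwise disjoint, and conjugate so that $\partial B=S$. Use Euclidean coordinates on $\partial X$ with $\infty\notin\Omega$.

The complement in $\Omega$ of the translates of $B$ is connected, and it has dimension $n\geqslant3$. By general position there are embedded polygonal arcs $c_i\subset\Omega$ from $\partial B$ to $\sigma(w_i)\partial B$ with the following properties. They are radial at both ends, their interiors miss all translates of $B$, and the arcs $\sigma(w)c_i$ are pairwise disjoint.

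Place a small ball at each corner of $c_i$. Then fill the remaining part of each edge exactly, with a row of much smaller tangent balls centered on that edge. This gives a chain of externally tangent balls
\[
B=B_0,\ B_1,\ \dots,\ B_k=\sigma(w_i)B.
\]
If the balls are small enough, the boundary spheres of these chains and of their translates satisfy (N1) and (N2). We may also assume that $B_1,\dots,B_{m+2}$ lie in the first row, where $m=2\dim G$.

Choose $g_j\in G$ with $g_jB=B_j$, $g_0=1$ and $g_k=\sigma(w_i)$. A ball externally tangent to $B$ at $\xi$ is the image of the closure of $\partial X\setminus B$ under some $\exp(tE_\xi)$ with $t\neq0$. Hence $g_{j-1}^{-1}g_j=\exp(tE_\xi)h$, where $h$ exchanges the two sides of $S$. So $g_{j-1}^{-1}g_j$ is a link.

By Lemma~\ref{flex}, a small change of the first $m$ links makes their product flexible. This moves $B_1,\dots,B_m$ slightly. Replace $B_{m+1}$ by the ball whose diameter is the shortest segment from $B_m$ to $B_{m+2}$, and choose $g_{m+1}$ accordingly. The new $B_{m+1}$ is close to the old one, so we obtain a necklace. \EPf

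\subsection{Necklaces in complex hyperbolic space}

In the complex case the spheres have dimension $n-1$ in $\partial X=S^{2n-1}$, so we can obtain disjointness from general position.

\begin{lem}\label{generic}
Let $A\neq S$ be a sphere. Then $\exp(tE_\xi)S\cap A=\emptyset$ for almost every $(\xi,t)\in S\times\R$.
\end{lem}

\Pf The set $A\cap S$ is a proper analytic subset of $S$, so we may assume that $\xi\notin A$ and $t\neq0$. A point of $\exp(tE_\xi)S\cap A$ then has the form
\[
z=[v+it\la v,\xi\ra\xi],\qquad v\in S\setminus\{\xi\}.
\]
The real and imaginary parts of any lift of $z$ span the plane $\R v+\R\xi$, whose null lines are $\R v$ and $\R\xi$. So $z$ leaves at most two possibilities for $(\xi,t)$. The exceptional parameters therefore form a semialgebraic set of dimension at most $\dim A=n-1$, while $S\times\R$ has dimension $n$. \EPf

\Pf (of Proposition~\ref{exists}, complex case) Let $\mathcal O$ be the open set of spheres $A\subset\Omega$ such that $\sigma(w)A\cap A=\emptyset$ for all $w\neq1$.

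\smallskip

{\bf Closing up.} Fix $\zeta\in\Omega$. Both $\Omega$ and the stabilizer of $\zeta$ in $G$ are connected. Hence for each $i$ there is a path $g_s$ in $G$ from $1$ to $\sigma(w_i)$ with $g_s\zeta\in\Omega$ throughout. If $A$ is a small enough sphere near $\zeta$, then $g_sA\in\mathcal O$ along all these paths. Conjugate so that $A=S$. Then $S$ and all the $\sigma(w_i)S$ lie in one component of $\mathcal O$.

Consider the equivalence relation on $\mathcal O$ generated by tangency. Its classes are open, because the $E_\xi$ span $\mathfrak v$. So $S$ is joined to $\sigma(w_i)S$ by a chain of tangent spheres in $\mathcal O$.

Fix a reflection $r\in{\rm O}(n)\subset{\rm Isom}(Y)$, and put $u(\xi,t)=\exp(tE_\xi)r$. Note that $u(\xi,t)^{-1}=u(r\xi,-t)$. The chain gives a word $q_i$ in the letters $u(\xi,t)$ such that $\sigma(w_i)=q_ih_i$ with $h_i\in{\rm Isom}(Y)$, and every initial subword maps $S$ into $\mathcal O$. Appending $u(\xi,0)=r$ if necessary, we may assume that $h_i\in H$.

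By Lemma~\ref{flex} there is a flexible word $b$ in the same letters whose parameters $t$ are all very small. Write
\[
\sigma(w_i)=(b)\,(b^{-1})\,(b\,b^{-1}q_i)\,h_i .
\]
This is a product of three flexible \emph{blocks} and the fixed element $h_i$, which we absorb into the last letter. All the associated spheres lie in $\mathcal O$.

\smallskip

{\bf General position.} Let $Z$ be the manifold of parameters $(\xi,t)$, near the ones just found, for which all $p$ products are unchanged. On $Z$ conditions (N1) and (N3) hold, and all the spheres lie in $\mathcal O$.

Select one block in each of the $p$ words. By flexibility, forgetting the parameters of the selected blocks is a submersion from $Z$ to the space of the remaining parameters. So a property which holds for almost all values of the remaining parameters holds almost everywhere on $Z$. In particular, almost everywhere on $Z$ all the $t$ are non-zero.

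It remains to show that, for given distinct non-adjacent vertices $v,v'$, we have $A_v\cap A_{v'}=\emptyset$ almost everywhere on $Z$. Each block corresponds to an $F$-orbit of segments of $T$. Since there are three blocks in each word, we can select one in each word so that neither $v$ nor $v'$ is interior to a selected segment. Removing the interiors of the selected segments leaves the disjoint union of the translates of a finite tree $T_0$, rooted at the identity vertex.

The spheres of $T_0$ are obtained by reading the word for $w_i$ forwards from its beginning, or backwards from its end. Thus the sphere at a non-root vertex $y$ has the form $g\exp(tE_\xi)S$, where $gS$ is the sphere at the parent $y'$ of $y$. Here $g$ depends only on the edges closer to the root, and $(\xi,t)$ is, up to the change $(\xi,t)\mapsto(r\xi,-t)$, the free parameter of the edge $y'y$.

Add the vertices of $T_0$ one at a time, parents first, together with their translates. We claim that for almost all parameters the spheres placed so far are disjoint, except for adjacent ones, which are tangent. This is true for the root since $S\in\mathcal O$. When $y$ is added, each earlier sphere $A_z$ with $z\neq y'$ is different from $A_{y'}$ and does not depend on the parameter of $y$. By Lemma~\ref{generic} it misses $A_y$ for almost every value of that parameter. Moreover $A_y$ misses its own translates, since $A_y\in\mathcal O$. There are countably many conditions, so the claim follows from Fubini's theorem. It applies in particular to $v$ and $v'$. \EPf

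\section{Bending deformations}\label{bending}

\subsection{The general construction}

Let $\Gamma<H$ be discrete, and let $\W$ be a locally finite $\Gamma$-invariant family of pairwise disjoint hyperplanes, called \emph{walls}. The closures of the complementary regions are called \emph{tiles}. A \emph{bending datum} assigns a rotation about $W$ to each wall $W$ and each direction of crossing it. We require that reversing the direction inverts the rotation, and that the assignment is $\Gamma$-equivariant.

Fix a base tile $Q_0$. For a tile $Q$, let $f_Q\in G$ be the product, from left to right, of the rotations met on the way from $Q_0$ to $Q$. The \emph{pleated map} $f:Y\to X$ is equal to $f_Q$ on $Q$. It is continuous and 1-Lipschitz. The \emph{bending deformation} is
\[
\rho(\gamma)=f_{\gamma Q_0}\,\gamma .
\]
Equivariance of the datum shows that $\rho$ is a homomorphism and that $f\circ\gamma=\rho(\gamma)\circ f$. This is the construction of \cite{JM}. If two bending data agree on a convex set, their pleated maps differ there by an element of $G$.

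\subsection{Unfolding a necklace into the lattice}\label{opening}

The next lemma shows that every link is a limit of elements of the form (rotation)$\,\cdot\,$(lattice element).

\begin{lem}\label{mix}
Let $\xi\in S$ and $h\in H^-$. There exist a spacelike vector $\nu$ and an element $\gamma\in\Gamma_0$ such that $\nu^\perp$ is cocompact, $\nu$ is arbitrarily close to $\xi$, and $r_\nu\gamma$ is arbitrarily close to $h$.
\end{lem}

\Pf Let $(a_s)$ be the transvections along a geodesic, with attracting point $\xi$ and repelling point $\eta$. Let $r$ be the reflection in a hyperplane $W_0$ perpendicular to this geodesic. Then $ra_s=a_{-s}r$, and $a_sr$ is the reflection in $a_{s/2}W_0$.

Every element of $H$ near $1$ can be written $n_0p_0$, where $n_0$ is unipotent and fixes $\eta$, $p_0$ fixes $\xi$, and both are near $1$. The conjugates $a_{-s}p_0a_s$ stay near $1$, uniformly for $s\geqslant0$. By (A2), for all large $s$ there is
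\[
\gamma=n_0p_0a_sv=n_0a_sp'v\in\Gamma_0,
\]
with $n_0$ and $p'=a_{-s}p_0a_s$ near $1$, and $v$ near $rh$.

The hyperplane $n_0a_{s/2}W_0$ has a normal vector $\nu$ close to $\xi$, and $r_\nu=n_0a_srn_0^{-1}$. Therefore
\[
r_\nu\gamma=n_0\,a_sra_s\,p'v=n_0\,r\,p'v,
\]
which is close to $h$. Finally, keep $\gamma$ fixed and use (A1) to move $\nu$ slightly so that $\nu^\perp$ is cocompact. \EPf

\begin{prop}\label{schottky}
After conjugating $\sigma$, we can embed $F$ in $\Gamma_0$ as a Schottky group, with domain of discontinuity $\Omega_F\subset S$, and find walls $\W$ and a bending datum for $F$ such that:
\begin{enumerate}
\item The walls are cocompact and have pairwise disjoint closures. Each tile has finitely many sides. The group $F$ permutes the walls and the tiles freely, with finitely many orbits.
\item The angles lie in $(-\pi,\pi)$, and the bending deformation of $F$ is $\sigma$.
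\item The pleated map extends to a continuous map $f:Y\cup\Omega_F\to X\cup\Omega$ which is injective on $\Omega_F$.
\item The map from angles to ${\rm Hom}(F,G)$ is a submersion at the given angles.
\end{enumerate}
\end{prop}

\Pf Take a necklace. For each of its links $u=\exp(tE_\xi)h$ choose $\nu$ and $\gamma$ as in Lemma~\ref{mix}, and replace $u$ by
\[
u'=R\gamma,\qquad R=\exp(t'E_\nu)\,r_\nu .
\]
As the approximations improve, the product $u'_{i,1}\cdots u'_{i,k_i}$, as a function of the variables $t'$, converges locally in $C^1$ to the original product as a function of the variables $t$. By (N3) we can therefore choose $t'$ close to $t$ so that
\[
u'_{i,1}\cdots u'_{i,k_i}=\sigma(w_i)
\]
holds exactly, and the product is still a submersion at that point.

The element $R$ is a rotation about $\nu^\perp$ of angle $\pi+t'\varepsilon$. Here $\varepsilon$ is the small positive number $\la\nu,\nu\ra^{1/2}$ in the real case, and $\la\nu,\nu\ra$ in the complex case. So the angle is not in $\pi\Z$, and we take its representative in $(-\pi,\pi)$. Define $g'_v$ and $A'_v=g'_vS$ from the elements $u'$ as before. These spheres still satisfy (N1) and (N2).

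Define $\iota:F\to\Gamma_0$ by $\iota(w_i)=\gamma_{i,1}\cdots\gamma_{i,k_i}$. For the $j$-th vertex $v$ on the segment from $w$ to $ww_i$, put $\delta_v=\iota(w)\gamma_{i,1}\cdots\gamma_{i,j}$. To an edge from $v$ to the next vertex $v'$, labelled $R\gamma$, associate the cocompact wall $W=\delta_v\nu^\perp$ and the rotation $\delta_vR\delta_v^{-1}$.

We check that these walls are arranged like the edges of $T$. For the edge above, $\delta_v^{-1}W=\nu^\perp$ cuts off a small half-space near $\xi$. Likewise $\delta_{v'}^{-1}W=(r_\nu\gamma)^{-1}\nu^\perp$ cuts off a small half-space near $h^{-1}\xi$. These two points are the images of the tangency point $A_v\cap A_{v'}$ under $g_v^{-1}$ and $g_{v'}^{-1}$.

By (N2), the tangency points on a given sphere are distinct. So at each vertex $v$ the small half-spaces have disjoint closures, if the approximations are good enough. Let $Q_v$ be the image under $\delta_v$ of the closure of their complement.

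The element $r_\nu\gamma$ sends the small side of $(r_\nu\gamma)^{-1}\nu^\perp$ to the small side of $\nu^\perp$, because it is close to $h$. Hence $\gamma$ sends it to the large side of $\nu^\perp$. This says that $Q_v$ and $Q_{v'}$ lie on opposite sides of $W$. The distances between the sides of a tile are bounded below. It follows that the $Q_v$ tile $Y$ with dual tree $T$, that $\iota$ is injective with Schottky image, and that $\Omega_F=\bigcup_v\partial_\infty Q_v$. This proves 1.

Take as base tile the one at the identity vertex. Induction along $T$ gives $f_{Q_v}=g'_v\delta_v^{-1}$. So the bending deformation sends $\iota(w)$ to $\sigma(w)$, which proves 2 and 4.

Finally, $f$ maps $\partial_\infty Q_v$ injectively into $A'_v\subset\Omega$. The spheres at non-adjacent vertices are disjoint. By (\ref{meet}), the spheres at adjacent vertices meet exactly in $f(\partial W)$, where $W$ is the common wall. This proves 3. \EPf

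From now on we regard $F$ as a subgroup of $\Gamma_0$, and fix a point $o$ in the interior of the base tile. Let $C$ be a closed metric neighborhood, of positive radius, of the convex hull of the limit set of $F$. It is convex, and $C/F$ is compact.

We take the radius so large that $C$ contains $o$, that $C$ meets every wall, and that
\begin{equation}\label{core}
\mbox{every segment joining two distinct walls meets the interior of } C.
\end{equation}
This is possible. Indeed such a segment contains one joining two sides of a tile, and there are finitely many such pairs of sides modulo $F$. The segments joining two hyperplanes with disjoint closures all meet a fixed compact set.

The map $f$ may distort $C$ very badly. The next lemma says that it does not backtrack anywhere else.

\begin{lem}\label{local}
There is a constant $\kappa>0$ such that, for all $x,y\in Y$:
\begin{enumerate}
\item If $[x,y]$ misses ${\rm int}\,C$, then $d(fx,fy)\geqslant d(x,y)-\kappa$.
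\item If $z\in[x,y]\setminus{\rm int}\,C$, then $d(fx,fy)\geqslant d(fx,fz)+d(fz,fy)-\kappa$.
\end{enumerate}
\end{lem}

\Pf In case 1 the segment meets at most one wall, by (\ref{core}). Its image is a geodesic with at most one corner. The turning angle is bounded by the largest absolute value of a bending angle, which is less than $\pi$. This gives 1. Since $f$ is 1-Lipschitz, it also gives 2 for such segments.

Next we prove 2 for $z\in\partial C$. Suppose that it fails for triples $x_m,z_m,y_m$, with constants tending to infinity. Translating by $F$ and passing to a subsequence, we may assume that $z_m\to z\in\partial C$. The Gromov product of $fx_m$ and $fy_m$ at $fz_m$ tends to infinity. So we may also assume that $fx_m$ and $fy_m$ converge to the same point $\zeta\in\partial X$, and that $x_m\to x$ and $y_m\to y$ in $S$.

The geodesic $(x,y)$ contains $z$, which lies outside the convex hull of the limit set. So one of its endpoints, say $y$, is in $\Omega_F$, and $\zeta=f(y)\in\Omega$. If $x\in\Omega_F$ then $f(x)=f(y)$, contradicting injectivity. Otherwise $x_m=w^{(m)}x'_m$, where $w^{(m)}\to\infty$ in $F$ and $x'_m$ lies in a fixed finite union of tiles. The points $fx'_m$ stay in a compact subset of $X\cup\Omega$, whereas $\sigma(w^{(m)})fx'_m\to\zeta\in\Omega$. This contradicts properness.

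In the remaining case $[x,y]$ meets ${\rm int}\,C$. By convexity we may assume that there is a point $z'\in[z,y]\cap\partial C$ such that $[x,z']$ misses ${\rm int}\,C$. Apply the two cases already treated to $(x,z',y)$ and to $(x,z,z')$, and use the triangle inequality for $fz,fz',fy$. \EPf

\subsection{Choosing the finite cover}

We now embed the Schottky picture in a finite cover of $Y/\Gamma_0$, in such a way that all other walls are far away.

\begin{prop}\label{cover}
Let $D\geqslant c_0$. There exist a finite-index subgroup $\Gamma<\Gamma_0$ containing $F$, and subgroups $\Delta_W<\Gamma$ preserving each side of $W$ for $W\in\W$, such that for all $\gamma\in\Gamma$ and $W,W'\in\W$:
\begin{itemize}
\item[(S1)] if $d(C,\gamma C)\leqslant D$ then $\gamma\in F$;
\item[(S2)] if $d(C,\gamma W)\leqslant D$ then $\gamma\in F\Delta_W$;
\item[(S3)] if $d(W,\gamma W')\leqslant D$ then $\gamma\in\Delta_WF\Delta_{W'}$.
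\end{itemize}
\end{prop}

\Pf Choose points $o_W\in W\cap C$, equivariantly under $F$. Put $d_W(y)=d(o_W,\pi_Wy)$, which is a 1-Lipschitz function of $y$. There is a constant $D_0$ such that:
\begin{itemize}
\item[(i)] $d_W\leqslant D_0$ on $C$ and on every wall other than $W$;
\item[(ii)] $\min(d_W,d_{W'})\leqslant D_0$ everywhere, if $W\neq W'$.
\end{itemize}
For (i), the closure in $Y\cup S$ of the union of $C$ and the other walls misses $\partial W$, and there are finitely many orbits of walls. Let $D_1$ be the resulting bound. For (ii), suppose that $d_W(y)>D_1+c_0$, and let $y'=\pi_{W'}y$. By (G1) the segment $[y,y']$ passes within $c_0$ of $W$. This whole segment projects to $y'$, so $d_{W'}(y)\leqslant D_1+c_0$. Thus $D_0=D_1+c_0$ works.

For each wall $W$, choose a finite-index subgroup $\Delta_W$ of its stabilizer in $\Gamma_0$ which preserves each side, and whose non-trivial elements move $o_W$ by more than $2D_0+D$. This is possible by residual finiteness, and we do it equivariantly under $F$. Let $K$ be generated by $F$ and the $\Delta_W$. Every $k\in K$ can be written
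\begin{equation}\label{normal}
k=\delta_1\cdots\delta_s\,w,\qquad w\in F,\quad \delta_j\in\Delta_{W_j}\setminus\{1\},\quad W_j\neq W_{j+1}.
\end{equation}
Let $s\geqslant1$, and let $y$ lie in $C$ or in a wall other than $W_s$. Induction on $s$, using (i) and (ii), shows that $y'=\delta_1\cdots\delta_sy$ satisfies
\begin{equation}\label{pingpong}
d(\pi_{W_1}y',\delta_1o_{W_1})\leqslant D_0,\qquad\mbox{hence}\qquad d_{W_1}(y')>D_0+D.
\end{equation}
By (i), $y'$ is then at distance more than $D$ from $C$ and from every wall other than $W_1$.

\smallskip

{\bf The group $K$ satisfies (S1)--(S3).} Condition (S1) is immediate from (\ref{pingpong}). For (S2), multiply $k$ on the right by an element of $\Delta_W$ so that either $s=0$ or $W_s\neq wW$. Then (\ref{pingpong}) excludes $s\geqslant1$. For (S3), do the same with $W'$, and also multiply on the left by an element of $\Delta_W$ so that either $s=0$ or $W_1\neq W$. Again (\ref{pingpong}) excludes $s\geqslant1$.

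\smallskip

{\bf The group $K$ is convex-cocompact.} For $k$ as in (\ref{normal}), put
\[
k_j=\delta_1\cdots\delta_j,\qquad a_j=k_{j-1}o_{W_j},\qquad b_j=k_jo_{W_j}.
\]
By (\ref{pingpong}), the projection of $ko$ to the hyperplane $k_{j-1}W_j$ is within $D_0$ of $b_j$. The projection of $o$ is within $D_0$ of $a_j$. This follows from (i) if $j=1$, and otherwise from (ii) and (\ref{pingpong}) applied to $k_{j-1}^{-1}o$. By (G1), the segment $[o,ko]$ passes within $D_0+c_0$ of every $a_j$ and $b_j$.

Any two consecutive points of the sequence $o,a_1,b_1,\dots,a_s,b_s,ko$ lie in a common $K$-translate of $C$ or of a wall. Hence $[o,ko]$ stays within a uniform distance of the union of these translates. The group $K$ acts cocompactly on this union, so its orbits are quasiconvex.

\smallskip

{\bf Passing to finite index.} Let $Z,Z'$ range over $C$ and a finite set of representatives for the walls modulo $F$. Their stabilizers in $K$ act cocompactly on them. So the elements $\gamma\in\Gamma_0$ with $d(Z,\gamma Z')\leqslant D$ lie in finitely many double cosets $K\gamma K$. By (A3) there is a finite-index subgroup $\Gamma\supset K$ which misses all of these except $K$ itself. Any element of $\Gamma$ satisfying the hypothesis of (S1), (S2) or (S3) then lies in $K$, and the conclusion follows. \EPf

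\subsection{Discreteness and faithfulness}

\Pf (of Theorem~\ref{main}) With $\kappa$ as in Lemma~\ref{local}, put $L=4(\kappa+c_0)$ and $D=8L$. Let $\Gamma$ be given by Proposition~\ref{cover}.

By (S3), the hyperplanes of $\Gamma\W$ are pairwise disjoint. They project to a closed embedded hypersurface of $Y/\Gamma$. Every wall meets $C$, so by (S2) an element of $\Gamma$ sending $W\in\W$ into $\W$ lies in $F\Delta_W$. Since $\Delta_W$ commutes with the rotations about $W$, the bending datum extends to a $\Gamma$-equivariant datum on $\Gamma\W$. Let $\hat f$ be its pleated map and $\rho$ its bending deformation.

By (S2), $\hat f=f$ on the $D$-neighborhood of $C$. In particular $\rho|_F=\sigma$. If $F\cap\gamma F\gamma^{-1}$ contains a non-trivial element, then its axis lies in $C\cap\gamma C$, so $\gamma\in F$ by (S1). Thus $F$ is malnormal.

\smallskip

{\bf Charts.} Call a subset of $Y$ a \emph{chart} if $\hat f=g\circ f\circ\gamma^{-1}$ on it, for some $g\in G$ and $\gamma\in\Gamma$. The $D$-neighborhood of each translate of $C$ is a chart.

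Every ball of radius $D/2$ is also a chart. This is clear if it meets at most one hyperplane of $\Gamma\W$. If it meets two, then by (S3) they belong to a common family $\gamma\W$. By (\ref{core}) the ball meets $\gamma C$, so it lies in the $D$-neighborhood of $\gamma C$.

\smallskip

{\bf The main estimate.} Let $\gamma\in\Gamma\setminus F$. The segment $[o,\gamma o]$ meets the translates of $C$ in disjoint subsegments. By (S1) these are separated by gaps of length greater than $8L$. Divide each gap into intervals of length between $L$ and $2L$. Let $z_1,\dots,z_{N-1}$ be the division points interior to the gaps, in order, and put $z_0=o$ and $z_N=\gamma o$.

Each segment $[z_{j-1},z_{j+1}]$ either has length at most $4L$, or lies within $4L$ of a single translate of $C$. So it is contained in a chart. The point $z_j$ lies outside all translates of $C$. Writing $d_j=d(\hat fz_{j-1},\hat fz_j)$, Lemma~\ref{local} gives
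\[
d(\hat fz_{j-1},\hat fz_{j+1})\geqslant d_j+d_{j+1}-\kappa .
\]
Each segment $[z_{j-1},z_j]$ begins or ends with a subsegment of length $L$ which misses the interiors of all translates of $C$. The two parts of Lemma~\ref{local} then give $d_j\geqslant L-2\kappa\geqslant2(\kappa+c_0)$. By (G2),
\begin{equation}\label{estimate}
d(\hat fz_0,\hat fz_N)\ \geqslant\ \frac12\sum_{j=1}^Nd_j\ \geqslant\ N(\kappa+c_0).
\end{equation}

\smallskip

{\bf Proof of (a).} Suppose that $d(o,\rho(\gamma)o)=d(\hat fo,\hat f\gamma o)$ is at most a given constant. There are finitely many such $\gamma$ in $F$, because $\sigma$ is discrete and faithful. For $\gamma\notin F$, the estimate (\ref{estimate}) bounds $N$ and each $d_j$.

The group $F$ acts cocompactly on the $D$-neighborhood of $C$, and properly on $X$. So for $x,y$ in this neighborhood, a bound on $d(fx,fy)$ gives a bound on $d(x,y)$. Each segment $[z_{j-1},z_j]$ either has length at most $2L$ or lies in a translate of this neighborhood. Hence its length is bounded, and so is $d(o,\gamma o)$.

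Thus the orbit map of $\rho$ is proper. As $\Gamma$ is torsion-free, $\rho$ is discrete and faithful.

\smallskip

{\bf Proof of (b).} The bending hypersurface is compact, so each cusp group preserves a horoball which misses $\Gamma\W$. On this horoball $\hat f$ is an element of $G$, and this element conjugates the inclusion of the cusp group to its image under $\rho$.

Let $\gamma$ be loxodromic and not conjugate into $F$. By (S1), its axis is not contained in a translate of $C$. By periodicity, the axis meets the translates of $C$ in segments of bounded length, if at all. Subdivide the whole axis as above, using intervals of length $L$ if it misses every translate. The intervals have bounded length, and (\ref{estimate}) applies to any finite run of them. So the displacement of $\rho(\gamma)^m$ grows linearly in $m$, and $\rho(\gamma)$ is loxodromic.

\smallskip

{\bf Proof of (c).} Since $F$ is convex-cocompact in $H$, it is undistorted in $\Gamma$. If $\rho(\Gamma)$ is geometrically finite, then so is $\sigma(F)$, by Hruska's theorem.

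If $\sigma$ is convex-cocompact, then $f$ is a quasi-isometric embedding on the $D$-neighborhood of $C$. As the $d_j$ are bounded below, we get $d_j\geqslant c\,d(z_{j-1},z_j)$ for a uniform $c>0$. By (\ref{estimate}), $\hat f$ is a quasi-isometric embedding on $\Gamma o$. When $\Gamma$ is cocompact, this means that $\rho$ is convex-cocompact. \EPf

\section{Examples in all dimensions}\label{examples}

The group $H$ acts properly on $X\cup(\partial X\setminus S)$, and preserves each component of $\partial X\setminus S$. So Theorem~\ref{main} applies to every discrete and faithful $\sigma:F\to H$, with $\Omega$ such a component. We first record that the construction is compatible with limits.

\begin{prop}\label{limits}
Let $\sigma_m\to\sigma$ be discrete and faithful representations of $F$ into $H$. Assume that $\sigma_m(w^{(m)})\to\infty$ in $H$ whenever $w^{(m)}\to\infty$ in $F$. Then $\Gamma$ and $\rho$ can be chosen in Theorem~\ref{main} so that $\rho$ is a limit of bending deformations $\rho_m$ of $\Gamma$ which satisfy the conclusions of the theorem for $\sigma_m$.
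\end{prop}

\Pf The assumption makes the actions on $X\cup\Omega$ uniformly proper. That is, for every compact set $Z\subset X\cup\Omega$ there is a finite subset of $F$ outside which $\sigma_m(w)Z\cap Z=\emptyset$ for all $m$. This follows from the properness of the action of $H$.

Apply Proposition~\ref{schottky} to $\sigma$, and conjugate the $\sigma_m$ along with it. By part 4 of that proposition, for large $m$ we can realize $\sigma_m$ with the same walls, and with angles converging to those of $\sigma$. By uniform properness the corresponding spheres satisfy (N1) and (N2) for large $m$. So the pleated maps $f_m$ also satisfy part 3, and they converge to $f$ uniformly on compact subsets of $Y\cup\Omega_F$.

The constant in Lemma~\ref{local} can be chosen independent of $m$. For part 1 this holds because the angles converge. For part 2, repeat the compactness argument with the $m$-th triple mapped by $f_m$, using uniform properness in the last step. The group $\Gamma$ depends only on $F$, $\W$, $C$ and $\kappa$, so one group serves for all large $m$. \EPf

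\subsection{Degenerate representations}

\Pf (of Theorem~\ref{degenerate}) Let $F$ have rank 2, and regard ${\rm PSL}(2,\C)\simeq\SO^0(3,1)$ as a subgroup of $H$. We first recall why the boundary of the set of Schottky representations in ${\rm Hom}(F,{\rm PSL}(2,\C))$ contains uncountably many conjugacy classes of purely loxodromic representations.

By Chuckrow \cite{Ch}, the representations in this boundary are discrete and faithful. Remove from ${\rm Hom}(F,{\rm PSL}(2,\C))$ the hypersurfaces ${\rm tr}^2(w)=4$ for $w\neq1$, together with any countable set of conjugacy classes. What remains is connected and dense. It meets both the Schottky set and the complement of its closure, so it meets the boundary.

Let $\sigma$ be a purely loxodromic boundary point. It is not a Schottky representation, so its limit set is all of $\partial{\rm H}^3_\R$, by Maskit \cite{Ma}. In particular it is geometrically infinite. Theorem~\ref{main} gives a discrete, faithful and geometrically infinite bending deformation $\rho$. It is type-preserving by part (b), since $\sigma$ is purely loxodromic.

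There are only countably many finite-index subgroups of $\Gamma_0$, and countably many embeddings of $F$ in each. So uncountably many conjugacy classes of $\sigma$ give the same $\Gamma$ and the same embedding. If two of the resulting $\rho$ are conjugate in $G$, then the two $\sigma$ are conjugate in $G$. The conjugating element preserves their limit set, so they are conjugate in ${\rm Isom}({\rm H}^3_\R)$. Hence the $\rho$ fall into uncountably many conjugacy classes.

By Sullivan's stability theorem \cite{Su}, a free Kleinian group of rank 2 all of whose small deformations in ${\rm PSL}(2,\C)$ are faithful is convex-cocompact. So $\sigma$ is a limit of non-faithful representations. By part 4 of Proposition~\ref{schottky}, these extend to bending deformations of $\Gamma$ converging to $\rho$.

Finally, let $\sigma_m\to\sigma$ be Schottky representations. The manifold ${\rm H}^3_\R/\sigma(F)$ is tame \cite{Ag,CG}, and an algebraic limit which is tame and has full limit set is a strong limit (Section 9 of \cite{Ca}). We check the assumption of Proposition~\ref{limits}. If $\sigma_m(w^{(m)})$ converges along a subsequence, then its limit is $\sigma(w)$ for some $w\in F$, by strong convergence. Then $\sigma_m(w^{(m)}w^{-1})\to1$, and J\o rgensen's inequality forces $w^{(m)}=w$ eventually along that subsequence.

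So Proposition~\ref{limits} applies, and we take $\Gamma$ and $\rho$ from it in the argument above. When $\Gamma_0$ is cocompact, the $\rho_m$ are convex-cocompact by Theorem~\ref{main}(c). \EPf

Note: For $n=3$ this applies to suitable finite covers of every Bianchi orbifold and of the figure-eight knot complement, with target either $\SU(3,1)$ or $\SO(4,1)$. The hypersurface is closed, in contrast with the modular surface used in \cite{BPW}. This is why the obstruction found there in $\SO(4,1)$ does not arise.

\subsection{Representations with infinitely many cusps}

\Pf (of Theorem~\ref{cusps}) M.~Kapovich \cite{K1} constructed a finitely generated free discrete subgroup of ${\rm Isom}({\rm H}^4_\R)$ with infinitely many conjugacy classes of maximal parabolic subgroups. Passing to a subgroup of index at most 2, we may assume that it lies in $\SO^0(4,1)<H$. Apply Theorem~\ref{main} to it.

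The group $\Gamma$ is torsion-free and Gromov-hyperbolic, so the maximal parabolic subgroups of $\rho(\Gamma)$ are cyclic. Since $F$ is malnormal, its maximal cyclic subgroups are maximal cyclic in $\Gamma$, and two of them are conjugate in $\Gamma$ only if they are conjugate in $F$. So the infinitely many classes for $\sigma(F)$ give infinitely many classes for $\rho(\Gamma)$. \EPf

The degenerate groups of Bers lie on the boundary of quasi-Fuchsian space. Ours lie on the boundary of the set of convex-cocompact representations, but we have not identified the component.

\begin{question}\label{path}
Let $n\geqslant3$. Is there a cocompact lattice of $\SO(n,1)$ for which the component of the inclusion, in the set of convex-cocompact representations into $G$, has a geometrically infinite representation on its boundary?
\end{question}

\end{document}
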